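\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\pa}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf 1}

\title[Kinetic blocking for point vortices]{On the point vortex system near thermal equilibrium: Kinetic blocking and long-time behaviour of fluctuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $N$ identical point vortices in the plane, in the mean-field scaling and without regularisation or noise. Kinetic theory predicts that their radial distribution does not relax on the collisional time scale $N$, because the two-body collision operator vanishes. We prove this kinetic blocking for the fluctuations around the Gibbs state at every nonnegative inverse temperature: radial fluctuations stay frozen up to time $N^{1+\alpha}$, for some $\alpha>0$. The proof rests on an explicit family of almost conserved quantities. We also identify the time averages of all other fluctuations on the same range of times.
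\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the motion of $N$ identical point vortices in the plane,
\begin{equation}\label{pv}
\dot x_i=\frac1N\sum_{j\ne i}K(x_i-x_j),\qquad K(x)=\frac{x^\perp}{|x|^2}=\nabla^\perp G(x),\qquad G(x)=\log|x|,
\end{equation}
where $\perp$ is the rotation by $\pi/2$. Set $J(x):=|x|^2/2$. The flow $\Phi_t$ of \eqref{pv} conserves the Lebesgue measure and the quantities $\sum_i x_i$, $\sum_iJ(x_i)$ and $\sum_{i<j}G(x_i-x_j)$. The last two exclude collisions, so the flow is global. For each inverse temperature $\beta\ge0$ it preserves the Gibbs measure
\begin{equation}\label{gibbs}
d\PP_N=\frac1{Z_N}\exp\Big(\frac\beta N\sum_{i<j}G(x_i-x_j)-\sum_iJ(x_i)\Big)dx_1\cdots dx_N .
\end{equation}
For large $N$, the vortices are distributed according to the radial probability density $\mu$ which solves
\begin{equation}\label{mf}
\mu=Z^{-1}\exp(\beta\,G\star\mu-J).
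\end{equation}
For $\beta=0$ this is the Lamb--Oseen vortex. The mean velocity is a differential rotation, $K\star\mu=\Omega\,x^\perp$, and $\Omega$ is a strictly decreasing function of $|x|$. Deviations from $\mu$ are described by the fluctuation field
\[
\xi_t(\varphi):=\frac1{\sqrt N}\sum_{i=1}^N\Big(\varphi(x_i(t))-\int\varphi\,d\mu\Big).
\]

The statistical mechanics of \eqref{pv} goes back to Onsager \cite{On}, and its mean-field limit was established in \cite{CLMP,Ki}. How the equilibrium is approached is a question of kinetic theory. Two-body correlations should act on the time scale $t\sim N$, through a collision operator of Lenard--Balescu type. Dubin and O'Neil \cite{DO} and Chavanis \cite{Ch1} derived this operator formally for radial distributions, and found that it vanishes when $\Omega$ is monotone. The radial distribution should then stay unchanged on the time scale $N$, although each vortex is expected to diffuse across the whole cloud in that time \cite{DJin}. This prediction is called \emph{kinetic blocking}. It has an older counterpart in one-dimensional plasmas \cite{Da}. Formal expansions and simulations indicate that relaxation takes a time of order $N^2$ and is caused by three-body resonances, see \cite{Fo,FC} and the review \cite{Ch2}.

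Rigorous results cover much shorter times. The convergence of \eqref{pv} to the Euler equation on bounded time intervals is proved in \cite{Sc,Se}. Gaussian fluctuations of Gibbs states are obtained in \cite{GR}, and linearised mean-field limits with singular forces are treated in \cite{DJ2}. For smooth Newtonian interactions near equilibrium, Duerinckx and Saint-Raymond \cite{DSR} identified the Lenard--Balescu correction at times $N^r$ with $r<1/18$. The work closest to our setting is that of Duerinckx and Jabin \cite{DJ1}, who obtained the onset of thermalisation of a tagged particle in systems of point-vortex type. The time scale $N$ has been reached for a tagged particle in a background that does not interact with itself \cite{BL}. For the radial fluctuations of \eqref{pv}, the invariance of $\PP_N$ shows at once that nothing happens for $t\ll N^{1/2}$, see \eqref{one} below. We know of no published result for point vortices that reaches $t\sim N$.

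In this work we prove kinetic blocking for the fluctuations around \eqref{gibbs}. For every $\beta\ge0$ there is $\alpha>0$ such that
\[
\E\sup_{0\le t\le N^{1+\alpha}}|\xi_t(g)-\xi_0(g)|\le C N^{-\alpha}
\]
for every radial $g\in C_c^\infty(\R^2)$, where $\E$ is the expectation under $\PP_N$. The kernel is not regularised, $\beta$ need not be small, and collective effects are fully taken into account.

The argument is organised as follows. In Section 2, we add an explicit two-body correction to $\xi(g)$ and show that the time derivative of the sum is, to leading order, a three-body term of size $1/N$. Its worst singularity cancels. This controls the times $t\ll N$. To go further, we show in Section 3 that the spectral measures of the linearised Euler operator are H\"older continuous once its kernel is removed. In Section 4, we deduce that the three-body term averages out in time, and we conclude with the main result, Theorem \ref{main}. Section 5 treats rough observables, time averages and perturbed initial laws. Appendix A contains the facts about $\mu$ and $\PP_N$ that we use.

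Estimating almost conserved quantities in the mean under an invariant measure is a method from the theory of lattices \cite{CM}. The averaging in Section 4 is a deterministic form of the Boltzmann--Gibbs principle of \cite{BR}. We stress that we do not reach the conjectured time $N^2$, and that negative temperatures and states far from equilibrium are not treated.

Throughout, $\jb x:=1+|x|$ and $(r,\theta)$ are polar coordinates, so that $\pa_\theta=x^\perp\cdot\nabla$. We write $\|\cdot\|_p$ for the norm of $L^p(\PP_N)$, and $L^q$ for $L^q(\mu^{\otimes n})$. Implicit constants may depend on $\beta$, $g$ and the Lebesgue exponents, but not on $N$. Positive \emph{exponents} denoted by $c$ or $C$ depend on $\beta$ only and may change from line to line.

\section{Explicit almost conserved quantities}

By Proposition \ref{app}, there is $\kappa_0>0$ such that
\begin{equation}\label{mu}
\nabla\mu=-\kappa\,x\mu,\qquad \kappa:=1-\beta\Omega\in[\kappa_0,1],\qquad e^{-J}\ls\mu\ls e^{-\kappa_0J}.
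\end{equation}
Moreover, $\Omega$ is a smooth positive function of $J\in[0,\infty)$, and
\begin{equation}\label{Om}
2J\Omega\uparrow1\ \text{ as }J\to\infty,\qquad -\pa_J\Omega\asymp(1+J)^{-2},\qquad|\nabla^j\Omega|\ls_j\jb x^{-2-j}.
\end{equation}
Consequently, for every interval $I$,
\begin{equation}\label{level}
\int_{\{\Omega\in I\}}\jb x^2d\mu\ls|I|.
\end{equation}

For a function $F$ of $n\le3$ points, let $F^\circ$ be obtained by subtracting the $\mu$-mean in each variable in turn, and let
\[
U_n(F):=N^{-n/2}\sum_{i_1,\dots,i_n\text{ distinct}}F^\circ(x_{i_1},\dots,x_{i_n}).
\]
Thus $\xi_t=U_1\circ\Phi_t$, and we abbreviate $\xi:=\xi_0$. We have
\begin{equation}\label{U}
\|U_n(F)\|_p\ls\|F\|_{L^q}\qquad\text{for } q\ge2,\quad1\le p<q .
\end{equation}
Indeed, under $\mu^{\otimes N}$ the sum over $i_1<\dots<i_n$ is a sum of martingale differences $d_{i_n}$. Burkholder's and Minkowski's inequalities give $\|\sum d_i\|_{L^q}^2\ls\sum\|d_i\|_{L^q}^2$. Using this $n$ times bounds $U_n(F)$ in $L^q(\mu^{\otimes N})$. The density of $\PP_N$ with respect to $\mu^{\otimes N}$ has all its moments bounded by Proposition \ref{app}, so \eqref{U} follows from H\"older's inequality.

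We call $F$ a \emph{pseudoscalar} if $F(Ox_1,\dots,Ox_n)=(\det O)F(x_1,\dots,x_n)$ for all $O\in O(2)$. This property is preserved by centring and by integrating out variables. A pseudoscalar function of one point is zero. Finally, we measure regularity by
\[
\|F\|_*:=\sup_X\frac{|F(X)|+|\nabla F(X)|}{\jb X}+\sup_{0<|X-X'|\le1}\frac{|\nabla F(X)-\nabla F(X')|}{\jb X\,|X-X'|^{1/2}} .
\]

We start with the evolution of one-body observables. For $\|\varphi\|_*<\infty$, set
\[
D\varphi(x,y):=K(x-y)\cdot(\nabla\varphi(x)-\nabla\varphi(y)),\qquad\Lambda\varphi(x):=\int D\varphi(x,y)\,d\mu(y).
\]
Then $\|D\varphi\|_{L^2}\ls\|\varphi\|_*$. Let $\nu:=\kappa\mu$. Integration by parts and \eqref{mu} give
\begin{equation}\label{ibp}
\int K(y-x)\cdot\nabla\varphi(y)\,d\mu(y)=\cG\pa_\theta\varphi(x),\qquad \cG f(x):=\int G(x-y)f(y)\,d\nu(y).
\end{equation}
Hence
\[
\Lambda=A\pa_\theta,\qquad A:=\Omega+\cG .
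\]
The operator $A$ is real, bounded and self-adjoint on $\cH:=L^2(\nu)$, whose norm is equivalent to that of $L^2$. It commutes with the action of $O(2)$. In particular $\int\Lambda\varphi\,d\mu=0$, and \eqref{pv} yields
\begin{equation}\label{one}
\frac d{dt}\xi_t(\varphi)=\Big(1-\frac1N\Big)\xi_t(\Lambda\varphi)+\frac1{2\sqrt N}\,U_2(D\varphi)\circ\Phi_t .
\end{equation}

Now fix a real radial function $g=\gamma(J)\in C_c^\infty(\R^2)$. Then $\Lambda g=0$, and our aim is to remove the last term of \eqref{one}. Since $\Omega$ is a diffeomorphism from $[0,\infty)$ onto $(0,\Omega(0)]$, there is a real $h\in C_c^\infty(\R)$ with $\gamma'(J)=h(\Omega)$. This is where the monotonicity behind kinetic blocking enters. From $K(x-y)\cdot x=K(x-y)\cdot y=-\pa_{\theta_x}G(x-y)$ we get
\begin{equation}\label{Dg}
Dg(x,y)=-\big(h(\Omega(x))-h(\Omega(y))\big)\,\pa_{\theta_x}G(x-y).
\end{equation}
The correction is given by the operator
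\begin{equation}\label{B}
B:=h(A)-h(\Omega),\qquad\text{which satisfies}\qquad[A,B]=[h(\Omega),\cG].
\end{equation}

\begin{proposition}\label{kernel}
The operator $B$ has a kernel $W_0$ with respect to $\nu$. The function $W:=W_0^\circ$ is real, symmetric and $O(2)$-invariant, and
\begin{equation}\label{W}
W(x,y)=a(x,y)G(x-y)+W_1(x,y),\qquad\|W_1\|_*<\infty,
\end{equation}
where $a$ is symmetric, smooth and bounded together with its derivatives. Moreover, almost everywhere,
\begin{equation}\label{hom}
(A\pa_\theta)_xW+(A\pa_\theta)_yW=-Dg .
\end{equation}
\end{proposition}

\begin{proof}
Let $G_x:=G(x-\cdot)$. We have $\|G_x\|_{L^4}\ls\log(2+|x|)$ and $\|\nabla G_x\|_{L^{4/3}}\ls1$. Bounding $\mu$ by a constant and scaling, we also find
\begin{equation}\label{Gx}
\|G_x-G_{x'}\|_{L^4}+\|\nabla G_x-\nabla G_{x'}\|_{L^{4/3}}\ls|x-x'|^{1/2}.
\end{equation}
It follows that
\begin{equation}\label{smooth}
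\|\cG f\|_{L^4}\ls\|f\|_{L^2},\qquad\|\cG f\|_*\ls\|f\|_{L^4}.
\end{equation}
Duhamel's formula and the first of these bounds give $\|e^{isA}\|_{L^4\to L^4}\ls\jb s$. Applying Duhamel's formula twice,
\[
e^{isA}-e^{is\Omega}=i\int_0^se^{i(s-\sigma)\Omega}\cG e^{i\sigma\Omega}d\sigma-\int_0^s\!\!\int_0^\sigma e^{i(s-\sigma)\Omega}\cG e^{i(\sigma-\sigma')A}\cG e^{i\sigma'\Omega}d\sigma'd\sigma .
\]
We write $h(\lambda)=\int\hat h(s)e^{is\lambda}ds$ and integrate this identity against $\hat h$. The first term produces the kernel $aG$, with
\[
a(x,y)=\int_0^1h'\big(t\,\Omega(x)+(1-t)\Omega(y)\big)\,dt .
\]
In the second term, $\cG e^{isA}\cG$ has the kernel $\Gamma_s(x,y)=\int G_x\,e^{isA}G_y\,d\nu$. By \eqref{Gx} and the bound on $L^4$, $\nabla_x\Gamma_s$ is H\"older continuous of order $1/2$ in both variables. The kernel $\Gamma_s$ is symmetric because $A$ is real, so $\|\Gamma_s\|_*\ls\jb s$. The phases cost a power of $\jb s$, and $\hat h$ decays rapidly. Hence $\|W_0-aG\|_*<\infty$.

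The symmetries of $W_0$ are those of $B$. The function $\int W_0(\cdot,y)\,d\mu(y)$ is radial, and its norm $\|\cdot\|_*$ is finite by \eqref{Gx}. This proves \eqref{W}, and shows that centring does not change the left-hand side of \eqref{hom}.

All terms in \eqref{hom} belong to $L^{4/3}$. It therefore suffices to integrate them against $\varphi(x)\psi(y)\,d\nu\,d\nu$, where $\varphi,\psi$ are bounded, $\pa_\theta\varphi=im\varphi$ and $\pa_\theta\psi=im'\psi$. By rotation invariance we may take $m'=-m$. After an integration by parts in the angle, the left-hand side gives
\[
-im\int\big(A\varphi\,B\psi-B\varphi\,A\psi\big)d\nu=-im\int\varphi\,[A,B]\psi\,d\nu .
\]
By \eqref{Dg}, the right-hand side gives $-im\int\varphi\,[h(\Omega),\cG]\psi\,d\nu$. The two agree by \eqref{B}.
\end{proof}

Our almost conserved quantity is
\[
Q:=\xi(g)+\frac1{2\sqrt N}\,U_2(W).
\]
Since $W$ is $C^1$ off the diagonal, we may differentiate along \eqref{pv}:
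\[
\frac d{dt}\sum_{i<j}W(x_i,x_j)=\frac1N\sum_{i<j}S(x_i,x_j)+\frac1N\sum_{i<j<k}R(x_i,x_j,x_k).
\]
Here, with $\nabla_1$ the gradient in the first argument,
\begin{align*}
S(x,y)&:=K(x-y)\cdot\big(\nabla_1W(x,y)-\nabla_1W(y,x)\big),\\
R(x_1,x_2,x_3)&:=\sum_{\{i,j,k\}=\{1,2,3\}}K(x_i-x_k)\cdot\nabla_1W(x_i,x_j),
\end{align*}
and the last sum has six terms. Both $S$ and $R$ are symmetric pseudoscalars. The individual terms of $R$ are in general not square integrable, but their sum is.

\begin{proposition}\label{derivative}
We have $S\in L^2$, $R\in L^3$ and
\begin{equation}\label{dQ}
\frac d{dt}Q\circ\Phi_t=\Big(\frac1{6N}\,U_3(R)+\frac1{2N^{3/2}}\,U_2(S+2Dg)\Big)\circ\Phi_t .
\end{equation}
\end{proposition}

\begin{proof}
Since $K\cdot\nabla G=0$, the part $aG$ of $W$ contributes $O(|G(x-y)|)$ to $S$. The part $W_1$ contributes $O(\jb{(x,y)}|x-y|^{-1/2})$. Thus $S\in L^2$.

For $X=(x_1,x_2,x_3)$, let $\ell_{ij}:=|x_i-x_j|$ and $a_{ij}:=a(x_i,x_j)$. Let $\ell_-$ and $\ell_+$ be the smallest and the largest of the three distances. The middle one is at least $\ell_+/2$. We pair the terms of $R$ with the same $j$, which gives three expressions
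\[
K(x_i-x_k)\cdot\big(\nabla_1W(x_i,x_j)-\nabla_1W(x_k,x_j)\big),
\]
and we split $\nabla_1W=\nabla_1W_1+G\nabla_1a+a\nabla G$. The first part contributes $O(\jb X\ell_-^{-1/2})$. By the inequality $|\log u-\log v|\le|u-v|/\sqrt{uv}$, the second contributes $O((\ell_-\ell_+)^{-1/2}+\sum|\log\ell_{ij}|)$.

For the third part we sum all six terms. The quantity $\Delta:=(x_1-x_3)^\perp\cdot(x_1-x_2)$ is antisymmetric under permutations, so the sum equals
\[
\frac{\Delta}{(\ell_{12}\ell_{13}\ell_{23})^2}\Big(\ell_{23}^2(a_{12}-a_{13})+\ell_{13}^2(a_{23}-a_{12})+\ell_{12}^2(a_{13}-a_{23})\Big).
\]
We may assume that $\ell_-=\ell_{23}$. The bracket can be written as
\[
(\ell_{23}^2-\ell_{12}^2)(a_{12}-a_{13})+(\ell_{13}^2-\ell_{12}^2)(a_{23}-a_{12})=O(\ell_-\ell_+^2).
\]
As $|\Delta|\le\ell_-\ell_+$, this part is $O(1/\ell_+)$. Altogether,
\[
|R|\ls(\ell_-\ell_+)^{-1/2}+\jb X\big(1+\ell_-^{-1/2}\big).
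\]
This is in $L^3$, because $|z|^{-3/2}$ is locally integrable in $\R^2$.

Next we integrate $R$ against $d\mu(x_3)$, for $x_1\ne x_2$. The terms with $k=3$ give $\Omega\pa_\theta W$ in each variable. Those with $j=3$ vanish, since $W=W^\circ$. Those with $i=3$ give $\cG\pa_\theta W$ in each variable by \eqref{ibp}, which applies because the two integrable singularities lie at different points. By \eqref{hom},
\[
\int R(x_1,x_2,x_3)\,d\mu(x_3)=-Dg(x_1,x_2).
\]
The one-point marginals of the pseudoscalars $R$, $S$ and $Dg$ vanish. Hence $S=S^\circ$, $Dg=(Dg)^\circ$ and
\[
\sum_{i<j<k}R=\sum_{i<j<k}R^\circ-(N-2)\sum_{i<j}Dg .
\]
The derivative of $\sqrt N\,Q$ is therefore
\[
\frac1N\sum_{i<j}Dg+\frac1{N^2}\sum_{i<j}S+\frac1{N^2}\sum_{i<j<k}R=\frac1{N^2}\sum_{i<j}(S+2Dg)+\frac1{N^2}\sum_{i<j<k}R^\circ ,
\]
which is \eqref{dQ}.
\end{proof}

By \eqref{U}, the derivative of $Q$ is $O(1/N)$. To pass the time $N$ we must use the oscillations of $U_3(R)$, which are governed by $\Lambda$.

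\section{Spectral estimates for the linearised equation}

Let $\cH_m\subset\cH$ consist of the functions $f(r)e^{im\theta}$, which we identify with their profiles $f$. We realise $\Lambda$ as the skew-adjoint operator equal to $imA$ on $\cH_m$. For $\beta=0$ its skew-symmetry was observed in \cite{GW}. Let $\Pi$ be the orthogonal projection of $\cH$ onto the sum of the radial functions and the linear functions. Sharp decay rates for the linearised Euler equation around monotone vortices are known \cite{BCV}. We need only a small power, uniformly in $m$, and we prove it directly.

In this section a prime denotes $d/dr$. Put $\varrho:=2\pi\kappa\mu$, so that $\|f\|_\cH^2=\int|f|^2\varrho\,r\,dr$. By symmetry we take $m\ge1$. On $\cH_m$, the function $\psi:=\cG f$ is
\begin{equation}\label{green}
\psi(r)=-\frac1{2m}\int_0^\infty\min\Big\{\frac rs,\frac sr\Big\}^mf(s)\varrho(s)\,s\,ds .
\end{equation}
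It solves $\psi''+\psi'/r-m^2\psi/r^2=\varrho f$. Thus $\cG\le0$ and $A\le\Omega(0)$ on $\cH_m$. With $\chi:=\psi/r$, we have
\begin{equation}\label{ode}
(r^3\chi')'=(m^2-1)r\chi+r^2\varrho f,\qquad(r^3\Omega')'=-r^3\varrho .
\end{equation}
The second identity follows from $2\Omega+r\Omega'=2\pi\mu$ and \eqref{mu}.

\medskip
\noindent$\bullet$ \textbf{Case A} ($m=1$): This mode can be diagonalised explicitly, as was done for the Lamb--Oseen vortex in \cite{LWZ}. Let $n(r):=\int_0^rs^3\varrho\,ds=-r^3\Omega'$, and write $f=ru$, so that $\|f\|_\cH^2=\int|u|^2dn$. For bounded $u$, define
\[
\tilde u(r):=\frac1{n(r)}\int_0^ru\,dn,\qquad Tf:=u-\tilde u .
\]
Since $(n|\tilde u|^2)'=(|u|^2-|u-\tilde u|^2)\,n'$, we get
\[
\int|Tf|^2dn=\int|u|^2dn-n(\infty)|\tilde u(\infty)|^2=\|(1-\Pi)f\|_\cH^2 .
\]
By \eqref{ode}, $\chi'=-\Omega'\tilde u$. Taking $u=1$ gives $\chi=-\Omega$, that is $Ar=0$. In particular $\Lambda\Pi=0$. For general $u$, integration by parts gives
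\[
\int_0^r(\Omega u+\chi)\,dn=n\,(\Omega\tilde u+\chi),
\]
which means that $TA=\Omega T$. By density this holds on $\cH_1$, and then $T\one_I(A)=\one_I(\Omega)T$ for every interval $I$. With \eqref{level}, we conclude that
\begin{equation}\label{caseA}
\|\one_I(A)(1-\Pi)f\|_\cH^2\ls|I|\,\sup|f/r|^2 .
\end{equation}

\medskip
For $m\ge2$ we show that approximate eigenfunctions are small in $L^1$. Let $\lambda\le\Omega(0)$, let $\eta>0$ be small, and let $f$ be a real profile with
\begin{equation}\label{quasi}
\|f\|_\cH\le1,\qquad\|e\|_\cH\le\eta,\qquad\text{where } e:=(A-\lambda)f=wf+\psi,\quad w:=\Omega-\lambda .
\end{equation}
We claim that, uniformly in $m$ and $\lambda$,
\begin{equation}\label{L1}
\|f\|_{L^1}\ls\eta^c .
\end{equation}
From \eqref{green} and the Cauchy--Schwarz inequality,
\begin{equation}\label{psi}
|\psi|+r|\psi'|\ls\min\{r,r^{-2}\}.
\end{equation}
Set $L:=\frac1{100}\log(1/\eta)$, and let $\Omega_L$ be the value of $\Omega$ at $J=L$. By \eqref{Om}, $\Omega_L\ge1/(4L)$.

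\medskip
\noindent$\bullet$ \textbf{Case B} ($m\ge2$ and $\lambda\le\Omega_L/4$): The kernel in \eqref{green} is at most $1/m$ times the kernel for $m=1$, in absolute value. For $m=1$ we know that $-\cG r=\Omega r$. Schur's test with the function $r$ therefore gives $-\cG\le\Omega/m$, and so $A\ge\Omega/2$ on $\cH_m$. Write $f=f_1+f_2$ with $f_1:=f\one_{\{J<L\}}$. By \eqref{mu}, $\|f_2\|_{L^1}\ls e^{-\kappa_0L/2}$. Testing \eqref{quasi} with $f_1$, and using that $\cG f_1$ is bounded, we find
\[
\frac{\Omega_L}4\|f_1\|_\cH^2\le\int f_1(A-\lambda)f_1\,d\nu\le\eta+\int|\cG f_1||f_2|\,d\nu\ls\eta+e^{-\kappa_0L/2}.
\]
This proves \eqref{L1}.

\medskip
\noindent$\bullet$ \textbf{Case C} ($m\ge2$ and $\Omega_L/4<\lambda\le\Omega(0)$): Now $w$ vanishes at one value $J=J_0$. Let $d:=\eta^{1/2}$ and consider the critical layer $\cB:=\{|w|<d\}$. For small $\eta$ we have $d\le\lambda/2$. By \eqref{Om}, $\cB$ is then contained in $\{J<16L\}$ and has length $O(dL^2)$ in the variable $J$.

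We first show that $\psi$ is small on $\cB$. On $[J_0,J_0+\eta]$ we have $|w|\ls\eta$. Since $\psi=e-wf$, it follows that $\int_{J_0}^{J_0+\eta}\psi^2\varrho\,dJ\ls\eta^2$. By \eqref{mu}, $|\psi|\ls d\,e^{8L}$ at some point of this interval. The derivative $\pa_J(r\psi)=\psi'+\psi/r$ is bounded by \eqref{psi}. Hence
\begin{equation}\label{layer}
|r\psi|\ls d\,e^{9L}\qquad\text{on }\cB .
\end{equation}

We next use a regularised form of the classical substitution $\chi/w$, cf.\ \cite{Ho}. By \eqref{ode}, the Wronskian $Y:=r^3(w\chi'-\Omega'\chi)$ satisfies
\[
Y'=(m^2-1)\,rw\chi+r^2\varrho\,e .
\]
Let $b:=1/w$ outside $\cB$ and $b:=w/d^2$ on $\cB$. By \eqref{psi}, $Y\chi b$ tends to zero as $r\to0$ and as $r\to\infty$. Therefore
\[
(m^2-1)\int_0^\infty r\chi^2\,wb\,dr+\int_0^\infty Y(\chi b)'\,dr=-\int e\psi b\,d\nu=O(\eta/d).
\]
Outside $\cB$, we have $wb=1$ and $Y(\chi b)'=Y^2/(r^3w^2)\ge0$. On $\cB$, we have $wb\ge0$, and \eqref{psi} and \eqref{layer} give
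\[
|Y(\chi b)'|\le r^3\Big(|\chi'|+\frac{|\Omega'\chi|}d\Big)^2\ls r\Big(1+\frac{|r\psi|^2}{d^2}\Big)\ls r\,e^{18L},\qquad r\chi^2\ls r .
\]
Since $r\,dr=dJ$, we obtain
\[
\|\psi\|_\cH^2\ls\int_0^\infty r\chi^2dr\ls\frac\eta d+dL^2e^{18L}\ls\eta^{1/4}.
\]
Thus $\|wf\|_\cH\ls\eta^{1/8}$. Separating the sets $\{|w|<s\}$ and $\{|w|\ge s\}$, we get from \eqref{level} that $\|f\|_{L^1}\ls s^{1/2}+\eta^{1/8}/s$. The choice $s=\eta^{1/12}$ proves \eqref{L1}.

\medskip
We collect the three cases in a statement on the plane waves $e_k(x):=e^{ik\cdot x}$.

\begin{proposition}\label{spec}
For every $k\in\R^2$ and every interval $I$ of length $\eta\le2$,
\[
\|\one_I(-i\Lambda)(1-\Pi)e_k\|_\cH^2\ls\jb k^2\eta^c .
\]
\end{proposition}

\begin{proof}
We may assume that $\eta$ is small. Let $v_m$ be the component of $e_k$ in $\cH_m$. Then $|v_m|\le1$, $|v_{\pm1}|\le|k|r$ and $\sum m^2\|v_m\|_\cH^2\ls|k|^2$. On $\cH_m$ the spectral projection is $\one_{I/m}(A)$, and $|I/m|\le\eta$. The mode $m=0$ is removed by $1-\Pi$. The modes $m=\pm1$ contribute $O(|k|^2\eta)$ by \eqref{caseA}.

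Let $|m|\ge2$, and let $f$ be a unit vector in the range of $\one_{I/m}(A)$. The real and imaginary parts of its profile satisfy \eqref{quasi}, with $\lambda$ a point of the spectrum in the closure of $I/m$. By \eqref{L1} and duality, $\|\one_{I/m}(A)v_m\|_\cH\ls\eta^c$. We use this for $|m|\le\eta^{-c}$. The remaining modes contribute $O(|k|^2\eta^{2c})$.
\end{proof}

\section{Kinetic blocking}

We first check that the fluctuations follow the linearised equation during a small power of $N$.

\begin{proposition}\label{lin}
For all $k\in\R^2$ and $t\in\R$,
\[
\|e^{t\Lambda}e_k\|_*\ls\jb k^2\jb t^C,\qquad\|\xi_t(e_k)-\xi(e^{t\Lambda}e_k)\|_{3/2}\ls\jb k^2\jb t^CN^{-1/2}.
\]
\end{proposition}

\begin{proof}
Let $\varphi_t:=e^{t\Lambda}e_k$. The group is unitary and commutes with $\pa_\theta$, so $\|\pa_\theta^2\varphi_t\|_\cH\ls\jb k^2$. Let $\Theta_t(x)$ be the rotation of $x$ by the angle $t\,\Omega(x)$. This map preserves $\mu$ and $|x|$. By \eqref{Om}, its derivatives of order one and two are $O(\jb t^2)$. For $j=0,1$, Duhamel's formula reads
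\[
\pa_\theta^j\varphi_t=(\pa_\theta^je_k)\circ\Theta_t+\int_0^t\big(\cG\pa_\theta^{j+1}\varphi_s\big)\circ\Theta_{t-s}\,ds .
\]
The case $j=1$ and the first bound in \eqref{smooth} give $\|\pa_\theta\varphi_t\|_{L^4}\ls\jb k^2\jb t$. The case $j=0$ and the second bound then give the estimate of $\|\varphi_t\|_*$. The same formulas show that $\varphi$ is $C^1$ in $(t,x)$. By \eqref{one},
\[
\frac d{ds}\xi_s(\varphi_{t-s})=\Big(-\frac1N\,\xi(\Lambda\varphi_{t-s})+\frac1{2\sqrt N}\,U_2(D\varphi_{t-s})\Big)\circ\Phi_s .
\]
We integrate from $0$ to $t$, and use \eqref{U} and the invariance of $\PP_N$.
\end{proof}

This short time is enough for the three-body term to average out.

\begin{proposition}\label{average}
There are $c_0\in(0,1/10)$, depending only on $\beta$, and times $\tau=\tau_N\in[1,N^{1/10}]$ such that
\[
\Big\|\frac1{2\tau}\int_{-\tau}^\tau U_3(R)\circ\Phi_t\,dt\Big\|_1\ls N^{-c_0}.
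\]
\end{proposition}

\begin{proof}
$\bullet$ \textbf{Step 1} (The stationary part). We claim that $\Pi^{\otimes3}R=0$. This function is a symmetric pseudoscalar. Decompose it according to whether it is radial or linear in each variable. Every component is again a pseudoscalar. Those which are linear in one or in three variables vanish, as we see by taking $O=-\mathrm{Id}$. The purely radial one is even under reflections, so it vanishes too. A pseudoscalar which is linear in $x_1$ and $x_2$ and radial in $x_3$ has the form $(x_1^\perp\cdot x_2)\,v(|x_3|)$. It is antisymmetric in $(x_1,x_2)$, so this component is zero as well. The same holds for its permutations.

\smallskip
$\bullet$ \textbf{Step 2} (Regularisation). Let $0<\delta<1$. Choose an $O(2)$-invariant cut-off $0\le\zeta\le1$ with $|\nabla\zeta|\ls1/\delta$, which equals one on $\{\ell_-\ge2\delta,\ |X|\le1/\delta\}$ and is supported in $\{\ell_-\ge\delta,\ |X|\le2/\delta\}$. The set $\{\zeta\ne1\}$ has measure $O(\delta^2)$. Since $R\in L^3$, we get $\|(1-\zeta)R\|_{L^2}\ls\delta^{1/3}$.

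By \eqref{W}, the $C^{1/2}$ norm of $\zeta R$ is $O(\delta^{-C})$. We convolve $\zeta R$ with a radial mollifier of $\R^6$ whose width is a large power of $\delta$. The result is a pseudoscalar $F\in C_c^\infty(\R^6)$ with
\begin{equation}\label{F}
\|R-F\|_{L^2}\ls\delta^{1/3},\qquad F=\int\hat F(k)\,e_{k_1}\otimes e_{k_2}\otimes e_{k_3}\,dk,\qquad\int|\hat F|\jb k^6dk\ls\delta^{-C}.
\end{equation}

\smallskip
$\bullet$ \textbf{Step 3} (Averaging along the linearised flow). For $\tau\ge1$, set
\[
F_t:=(e^{t\Lambda})^{\otimes3}F,\qquad\bar F:=\frac1{2\tau}\int_{-\tau}^\tau F_t\,dt .
\]
Rotations commute with $e^{t\Lambda}$, while reflections conjugate it to $e^{-t\Lambda}$. Since the time interval is symmetric, $\bar F$ is a pseudoscalar.

The function $(1-\Pi^{\otimes3})\,e_{k_1}\otimes e_{k_2}\otimes e_{k_3}$ is a sum of seven tensor products, each with at least one factor $(1-\Pi)e_{k_j}$. The spectral measure of a product is the convolution of the spectral measures of its factors. By Proposition \ref{spec}, it gives mass $O(\jb k^2\tau^{-c})$ to $[-\tau^{-1/2},\tau^{-1/2}]$. Outside this interval, the multiplier $\sin(\tau\lambda)/(\tau\lambda)$ of the time average is at most $\tau^{-1/2}$ in modulus. By Step 1, $\Pi^{\otimes3}F=\Pi^{\otimes3}(F-R)$. Hence \eqref{F} gives
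\begin{equation}\label{Fbar}
\|\bar F\|_{L^2}\ls\delta^{1/3}+\delta^{-C}\tau^{-c}.
\end{equation}

\smallskip
$\bullet$ \textbf{Step 4} (Return to the vortex flow). For continuous $H$, define $V(H)$ like $U_3(H)$, but summing over all triples of indices. Then
\[
V(\varphi_1\otimes\varphi_2\otimes\varphi_3)=\xi(\varphi_1)\xi(\varphi_2)\xi(\varphi_3).
\]
We apply Proposition \ref{lin} to one factor at a time, and bound the other two in $L^6(\PP_N)$ by \eqref{U}. With \eqref{F}, this gives
\begin{equation}\label{Vt}
\|V(F)\circ\Phi_t-V(F_t)\|_1\ls\delta^{-C}\tau^CN^{-1/2}\qquad\text{for }|t|\le\tau .
\end{equation}

It remains to compare $V$ with $U_3$. Let
\[
\mathcal CH(z):=\int\big(H^\circ(x,x,z)+H^\circ(x,z,x)+H^\circ(z,x,x)\big)\,d\mu(x).
\]
For $H=\varphi_1\otimes\varphi_2\otimes\varphi_3$, collecting the terms with equal indices shows that
\[
V(H)-U_3(H)-\xi(\mathcal CH)=\frac1{\sqrt N}\Big(\sum_{\rm cyclic}\xi(\varphi_1^\circ\varphi_2^\circ)\,\xi(\varphi_3)-\frac2N\sum_i(\varphi_1^\circ\varphi_2^\circ\varphi_3^\circ)(x_i)\Big).
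\]
The right-hand side is $O(N^{-1/2}\prod_j\|\varphi_j\|_*)$ in $L^1(\PP_N)$. Both $F$ and $\bar F$ are superpositions of such products, with factors controlled by Proposition \ref{lin}. Moreover $\mathcal CF=\mathcal C\bar F=0$, since these are pseudoscalar functions of one point. Therefore
\[
\|V(F)-U_3(F)\|_1+\|V(\bar F)-U_3(\bar F)\|_1\ls\delta^{-C}\tau^CN^{-1/2}.
\]
Combining this with \eqref{U}, \eqref{F}, \eqref{Fbar} and \eqref{Vt}, we arrive at
\[
\Big\|\frac1{2\tau}\int_{-\tau}^\tau U_3(R)\circ\Phi_t\,dt\Big\|_1\ls\delta^{1/3}+\delta^{-C}\big(\tau^{-c}+\tau^CN^{-1/2}\big).
\]
We may assume $C\ge3$. We take $\tau=N^{1/(4C)}$, and then $\delta=N^{-\varepsilon}$ with $\varepsilon>0$ small.
\end{proof}

Propositions \ref{derivative} and \ref{average} now give the main result.

\begin{theorem}\label{main}
For every $\beta\ge0$ there is $\alpha>0$ with the following property. Let the initial positions in \eqref{pv} have the law \eqref{gibbs}. Then for every radial $g\in C_c^\infty(\R^2)$ there is a constant $C_{\beta,g}$ such that, for all $N$,
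\[
\E\sup_{0\le t\le N^{1+\alpha}}|\xi_t(g)-\xi_0(g)|\le C_{\beta,g}\,N^{-\alpha}.
\]
\end{theorem}

\begin{proof}
Let $\alpha:=c_0/2$ and $T:=N^{1+\alpha}$. Cover $[0,T]$ by $n\ls T/\tau$ consecutive intervals $I_j$ of length $2\tau$. For $t\le T$,
\[
\Big|\int_0^tU_3(R)\circ\Phi_s\,ds\Big|\le\sum_j\Big|\int_{I_j}U_3(R)\circ\Phi_s\,ds\Big|+\max_j\int_{I_j}|U_3(R)|\circ\Phi_s\,ds .
\]
By the invariance of $\PP_N$ and Proposition \ref{average}, the sum has expectation $O(TN^{-c_0})$. The maximum has expectation at most $2\tau n^{2/3}\|U_3(R)\|_{3/2}\ls T^{2/3}\tau^{1/3}$. Thus \eqref{dQ} and \eqref{U} yield
\[
\E\sup_{t\le T}|Q\circ\Phi_t-Q|\ls TN^{-1-c_0}+T^{2/3}\tau^{1/3}N^{-1}+TN^{-3/2}\ls N^{-\alpha}.
\]
It remains to bound the correction $q_t:=Q\circ\Phi_t-\xi_t(g)$. Since $W\in L^{10}$, \eqref{U} gives $\|q_t\|_9\ls N^{-1/2}$. By \eqref{one} and \eqref{dQ}, $\|\dot q_t\|_{3/2}\ls N^{-1/2}$. Hence
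\[
\E\sup_{t\le T}q_t^4\le\E\,q_0^4+4\int_0^T\|q_t\|_9^3\,\|\dot q_t\|_{3/2}\,dt\ls TN^{-2}\le N^{-4\alpha}. \qedhere
\]
\end{proof}

\section{Long-time behaviour of fluctuations}

Since $\alpha$ does not depend on $g$, Theorem \ref{main} extends to rough observables. It also determines the time averages of all fluctuations.

\begin{theorem}\label{long}
Let $\beta\ge0$, and let $\alpha$ be as in Theorem {\rm\ref{main}}. For every radial $g\in L^2(\mu)$,
\begin{equation}\label{rough}
\lim_{N\to\infty}\ \sup_{0\le t\le N^{1+\alpha}}\E|\xi_t(g)-\xi_0(g)|=0 .
\end{equation}
If $T_N\to\infty$ and $T_N\le N^{1+\alpha}$, then for every $\varphi\in L^2(\mu)$,
\begin{equation}\label{erg}
\lim_{N\to\infty}\E\Big|\frac1{T_N}\int_0^{T_N}\xi_t(\varphi)\,dt-\xi_0(\Pi\varphi)\Big|=0 .
\end{equation}
\end{theorem}

\begin{proof}
By \eqref{U}, $\|\xi_t(\varphi)\|_1\ls\|\varphi\|_{L^2}$ uniformly in $t$ and $N$. So \eqref{rough} follows from Theorem \ref{main} by density, and it suffices to prove \eqref{erg} for $\varphi=e_k$. Since $\sum_ix_i$ is conserved, \eqref{rough} also holds for $g=\Pi e_k$.

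Let $\varepsilon>0$. By Proposition \ref{spec}, we can fix $\tau$ such that the average of $e^{t\Lambda}e_k$ over $[0,\tau]$ is within $\varepsilon$ of $\Pi e_k$ in $L^2$. By Proposition \ref{lin} and the invariance of $\PP_N$, uniformly in $s$,
\[
\Big\|\frac1\tau\int_s^{s+\tau}\xi_t(e_k)\,dt-\xi_s(\Pi e_k)\Big\|_1\ls\varepsilon+o(1).
\]
For $s\le T_N$ we may replace $\xi_s(\Pi e_k)$ by $\xi_0(\Pi e_k)$. We then average over $s=0,\tau,2\tau,\dots$. The last incomplete interval contributes $O(\tau/T_N)$.
\end{proof}

\begin{remark}
Take for $g$ the indicator function of a disc centred at the origin. The number of vortices in this disc varies by an amount of order $\sqrt N$ from one sample to another, by the central limit theorem and Proposition {\rm\ref{app}}. By \eqref{rough}, its change between time $0$ and any given time $t\le N^{1+\alpha}$ is only $o(\sqrt N)$.
\end{remark}

The same conclusion holds for a perturbed initial state. For a bounded real function $\varphi$, let the initial law be proportional to $e^{\xi(\varphi)}\PP_N$, and let $f_N(t)$ be the law of one vortex at time $t$. For $\beta=0$, for instance, the vortices are initially independent, with density $(1+N^{-1/2}\varphi^\circ+O(1/N))\mu$.

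\begin{corollary}
For every bounded radial $g$,
\[
\lim_{N\to\infty}\ \sup_{0\le t\le N^{1+\alpha}}\sqrt N\,\Big|\int g\,df_N(t)-\int g\,df_N(0)\Big|=0 .
\]
\end{corollary}

\begin{proof}
By Hoeffding's lemma and Proposition \ref{app}, all moments of $e^{\pm\xi(\varphi)}$ under $\PP_N$ are bounded. Hence the density of the initial law with respect to $\PP_N$ is bounded in $L^2(\PP_N)$. By exchangeability, the quantity to be estimated is then $O(\|\xi_t(g)-\xi_0(g)\|_2)$. This difference is bounded in $L^4(\PP_N)$ by \eqref{U}, and it tends to zero in $L^1(\PP_N)$ by \eqref{rough}. We conclude by interpolation.
\end{proof}

\begin{remark}
In the slow time $t/N$, the radial part of the perturbation is thus stationary in the limit, on every bounded interval. This is the linearisation at $\mu$ of the kinetic equation of {\rm\cite{DO,Ch1}}, whose right-hand side is zero.
\end{remark}

\appendix
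\section{The mean-field profile and the Gibbs measure}

We prove here the static facts used above. The bound on the partition function follows the Gaussian representation used for point vortices by Grotto and Romito \cite{GR}.

\begin{proposition}\label{app}
For every $\beta\ge0$, equation \eqref{mf} has a smooth radial solution satisfying \eqref{mu} and \eqref{Om}. For every $q<\infty$,
\[
\sup_N\Big\|\frac{d\PP_N}{d\mu^{\otimes N}}\Big\|_{L^q(\mu^{\otimes N})}<\infty .
\]
\end{proposition}

\begin{proof}
$\bullet$ \textbf{Step 1} (The profile). Write $2\pi\mu=\omega(J)$. By Newton's theorem, \eqref{mf} is equivalent to
\[
\pa_J\omega=-(1-\beta\Omega)\,\omega,\qquad\Omega(J)=\frac12\int_0^1\omega(sJ)\,ds,\qquad\int_0^\infty\omega\,dJ=1 .
\]
For $\beta=0$ we take $\omega=e^{-J}$. For $\beta>0$ we solve the first two equations, which are of Volterra type, with $\omega(0)\in(0,2/\beta)$. As long as $\kappa=1-\beta\Omega$ is positive, $\omega$ and $\Omega$ decrease, so $\kappa$ increases. The solution is therefore global and smooth, with $\kappa(0)\le\kappa\le1$. Its mass depends continuously on $\omega(0)$ and tends to zero with it. As $\omega(0)\to2/\beta$, the solution converges locally to the constant $2/\beta$, so the mass tends to infinity. Some value of $\omega(0)$ thus gives mass one, and \eqref{mu} holds. The bounds \eqref{Om} follow from
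\[
\Omega=\frac1{2J}\Big(1-\int_J^\infty\omega\Big),\qquad\pa_J\Omega=-\frac1{2J^2}\int_0^Js\,\kappa\,\omega\,ds,
\]
and the exponential decay of the derivatives of $\omega$.

\smallskip
$\bullet$ \textbf{Step 2} (Reduction to a continuous kernel). Let $\Psi:=G\star\mu$, and regard $G$ as the function $G(x-y)$ of two points. By \eqref{mf}, the density of $\PP_N$ with respect to $\mu^{\otimes N}$ is proportional to
\[
\exp\Big(\frac\beta N\sum_{i<j}G^\circ(x_i,x_j)-\frac\beta N\sum_i\Psi^\circ(x_i)\Big).
\]
The exponent has mean zero, so the normalising integral is at least one. Since $\Psi$ is bounded below, it suffices to bound the $\mu^{\otimes N}$-integral of $\exp(\frac bN\sum_{i<j}G^\circ)$ for each $b>0$. It is finite for each $N$, so we take $N$ large. Up to an additive constant, $-G=G_N+k_N$, where
\[
G_N(z):=\frac12\int_0^N\big(e^{-s|z|^2}-e^{-s}\big)\frac{ds}s,\qquad k_N(z):=\frac12\int_N^\infty e^{-s|z|^2}\frac{ds}s .
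\]
We have $k_N\ge0$ and $\int k_N\,dz=\pi/(2N)$. Hence $Nk_N^\circ$ is bounded below, and $k_N$ may be dropped at the cost of a constant factor. We are left with
\[
\mathcal Z:=\int\exp\Big(-\frac bN\sum_{i<j}G_N^\circ(x_i,x_j)\Big)d\mu^{\otimes N}.
\]
The kernel $G_N^\circ$ is continuous and positive semidefinite. From $|G_N|\le|G|$ and $G_N(0)\ls\log N$ we get
\[
\|G_N^\circ\|_{L^2}\ls1,\qquad\sigma(x):=G_N^\circ(x,x)\ls\log N+\log(2+|x|).
\]

\smallskip
$\bullet$ \textbf{Step 3} (Gaussian representation). Let $\phi$ be a centred Gaussian field with covariance $G_N^\circ$, and denote its expectation by $\mathbf E$. Then $\int\phi\,d\mu=0$ almost surely. With $\varepsilon^2:=b/N$,
\[
\mathcal Z=\mathbf E\,M^N,\qquad M:=\int e^{i\varepsilon\phi+\varepsilon^2\sigma/2}\,d\mu .
\]
For large $N$ we have $e^{\varepsilon^2\sigma/2}\ls\jb x$. Hence $|M|\le1+O(\log N/N)$, and $|M|^N$ is always bounded by a power of $N$ depending on $b$. Taylor's formula gives
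\[
\Big|M-1+\frac{\varepsilon^2}2Y\Big|\ls N^{-3/2}\,\Xi,\qquad Y:=\int(\phi^2-\sigma)\,d\mu,\qquad\Xi:=\int(1+|\phi|^3+\sigma^2)\jb x\,d\mu .
\]
Every moment of $\Xi$ is bounded by a power of $\log N$. The event $\{\Xi>\sqrt N\}$ thus has probability smaller than any power of $1/N$, and its contribution to $\mathcal Z$ is bounded. On its complement we have $\varepsilon^2Y\le1$, and so
\[
|M|\le e^{-\varepsilon^2Y/2}\big(1+O(1/N)\big),\qquad|M|^N\ls e^{-bY/2}.
\]
Finally, if $\lambda_j\ge0$ are the eigenvalues of $G_N^\circ$ on $L^2(\mu)$, then
\[
\mathbf E\,e^{-bY/2}=\prod_j(1+b\lambda_j)^{-1/2}e^{b\lambda_j/2}\le\exp\Big(\frac{b^2}4\|G_N^\circ\|_{L^2}^2\Big)\ls1 . \qedhere
\]
\end{proof}

\end{document}
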